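\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\bbS}{\mathbb S}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sw}{\mathsf w}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Flux insertion and the classification of\\ fractional quantum Hall phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

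\begin{abstract}
Inserting a unit of magnetic flux into a charge conserving gapped ground state $\omega$ of a two-dimensional lattice system produces a second pure state $\omega^D$, which in general carries an anyon. We prove that two such ground states lie in the same charge conserving phase if and only if their Hall conductances agree and the pairs $(\omega,\omega^D)$ are equivalent when the symmetry is ignored. The states may be fermionic, chiral and topologically ordered. We assume neither invertibility, nor Haag duality, nor stability of the gap. The main tool is a rigidity theorem: a small locally generated automorphism between two symmetric gapped states can be replaced by a symmetric one.
\end{abstract}

\section{Introduction}

The Hall conductance $\sigma$ of a two-dimensional insulator is constant along paths of gapped Hamiltonians that conserve charge. For interacting systems this is a theorem, and so is the quantization of $\sigma$ under various further hypotheses \cite{HM,BBDF,KS}. Bachmann, Shapiro and Tauber \cite{BST} express $\sigma$ as an index of two pure states: an invertible state $\omega$, and the defect state $\omega^D$ obtained from it by Laughlin's flux insertion \cite{Laughlin}. They leave the converse open. When are two states with the same index connected by a charge conserving path?

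The question is most interesting in the fractional case, where $\omega$ is not invertible and $\omega^D$ lies in another superselection sector. The flux quantum is then an abelian anyon of charge $\sigma$ \cite{BBDFanyon,KS,BCFO,Frac}, and its type is a second invariant. Topological field theory predicts that there is no third one. A charge conserving phase should be determined by the underlying phase without symmetry, the anyon created by a flux quantum, and the Hall conductance \cite{BBCW,CZBVB}.

In this work we prove this prediction for lattice systems. Suppose that a locally generated automorphism, which need not conserve charge, maps a symmetric gapped state $\omega_1$ to another one $\omega_2$, and maps the flux quanta of $\omega_1$ to those of $\omega_2$. Theorem~\ref{thm:main} states that, after adding finite-dimensional ancillas in a product state,
\[
\sigma(\omega_1)=\sigma(\omega_2)\quad\Longrightarrow\quad
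\omega_1\text{ and }\omega_2\text{ are related by a charge conserving evolution.}
\]
All these hypotheses are also necessary. For periodic data, the condition on the flux quanta is just the equality of two superselection sectors. For invertible states of electrons or spins it follows from the equality of the Hall conductances, and this answers the question of \cite{BST} up to stabilization.

Let us specify the scope. Interactions are assumed to decay like a stretched exponential. This class contains all finite-range interactions and is closed under the spectral flow, but it is smaller than the class used in \cite{BST}. The ancillas are bosons of arbitrary integer charge. We do not classify gapped phases in the absence of symmetry. The theorem determines how charge conservation refines that classification.

Most rigorous work on phases constructs invariants. Their completeness is known for spin chains with a finite symmetry group \cite{Ogata,KSY}. In two dimensions, Bols, De Roeck, De Wilde and Carvalho \cite{BDDC} prove it for finite groups and states prepared from a product state by a circuit that commutes with the symmetry. We know of no published completeness theorem that applies to a fractional quantum Hall state.

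The main obstacle is the passage from approximate to exact statements. Cutting and gluing a state with tails produces small errors everywhere in the plane. Near a product state such errors can be removed by stability of the gap. For a general gapped state no stability theorem is available, since the known ones require frustration-freeness and local topological order \cite{BHM,MZ}. We replace stability by two facts that follow from the gap alone. First, a local gate that almost fixes the ground state vector acts on it as an evolution whose generator is small \emph{in operator norm}. Second, symmetric states that are related by a small evolution are related by a symmetric one.

Section~\ref{sec:rigid} sets up the framework and proves these two facts. Section~\ref{sec:FQHE} defines flux insertion and contains the main theorem and its proof. Section~\ref{sec:special} treats periodic and invertible states.

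\section{Abstract rigidity theory}\label{sec:rigid}

\subsection{Algebraic framework}

A \emph{system} consists of a finite-dimensional $\ZZ_2$-graded Hilbert space $\mathfrak h$ and an even self-adjoint operator $q$ on $\mathfrak h$ with integer spectrum. Its algebra $\cA$ is the graded tensor product of copies of $B(\mathfrak h)$ indexed by $\ZZ^2$, and $\cA_Z$ is the subalgebra attached to $Z\subset\ZZ^2$. Spin systems and the CAR algebra over $\ell^2(\ZZ^2)\otimes\mathbb C^n$ are the main examples. We write $Q_Z=\sum_{x\in Z}q_x$, and $\rho_\phi$ for conjugation by $\ee^{\ii\phi Q_{\ZZ^2}}$. \emph{Symmetric} means invariant under every $\rho_\phi$. All states, generators and gates are even.

Stacking is the graded tensor product, with charges added. In a \emph{symmetric product state} each site is in a homogeneous eigenvector of $q$, which may depend on the site. Distances are taken in the maximum norm, and $B_x(s)$ is the ball of radius $s$ around $x$.

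\paragraph{Chains.} Let $a\in(0,1)$ and $R\geq1$. An even observable $A$ has \emph{size} $(\delta,R)$ at $x$ if
\[
\|A\|\le\delta,\qquad \dist(A,\cA_{B_x(s)})\le\delta\,\ee^{-(s/R)^a}\quad(s\ge0).
\]
A \emph{chain} $F=\sum_xF_x(t)$, $t\in[0,1]$, is a family of self-adjoint observables, measurable in $t$, such that each $F_x(t)$ has size $(\delta,R)$ at $x$ for common values of $a,\delta,R$. It is symmetric if each term is. We write $F\equiv F'$ if two chains define the same derivation.

The formal solution $U_F(t)$ of $\ii\dot U=FU$, $U(0)=1$, acts on observables by $U(A)=UAU^*$ and on states by $U\omega=\omega\circ U^{-1}$. We call $U_F=U_F(1)$ a \emph{locally generated automorphism} (LGA). Products and inverses of LGAs are generated by concatenating and reversing chains. We often use the interaction picture,
\begin{equation}\label{eq:int}
U_{F+G}=U_FU_{G'},\qquad G'(t)=U_F(t)^{-1}(G(t)).
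\end{equation}

\begin{defn}
A pure state $\omega$ is \emph{gapped} if there is a time-independent chain $H$, its \emph{parent Hamiltonian}, with
$\omega(A^*[H,A])\ge\omega(A^*A)-|\omega(A)|^2$ for all local $A$.
Two symmetric states are \emph{in the same charge conserving phase}, written $\omega_1\sim\omega_2$, if there are symmetric product states $\xi_1,\xi_2$ such that $\omega_1\otimes\xi_1$ and $\omega_2\otimes\xi_2$ live on the same system and are related by an LGA with a symmetric generator.
\end{defn}

Such an LGA yields a path of symmetric gapped Hamiltonians. One conjugates a parent Hamiltonian of the first state and then interpolates linearly to a parent Hamiltonian of the second.

\paragraph{Filters.} Let $\omega$ be gapped, with GNS vector $\Omega$ and dynamics $\tau_t$. Fix an even function $\sw\ge0$ with $\sw(0)>0$, $\int\sw=1$, $\sw(t)\le C\ee^{-|t|^{1/2}}$ and Fourier transform supported in $(-1,1)$; see \cite{BMNS}. Let $\mathsf W$ be the decaying solution of $\mathsf W'=\sw-\delta_0$, and put
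\[
\cF(A)=\int\sw(t)\tau_t(A)\dd t,\qquad \cG(A)=\int\mathsf W(t)\tau_t(A)\dd t .
\]
Then
\begin{equation}\label{eq:filter}
\cF(A)\Omega=\omega(A)\Omega,\qquad A=\cF(A)+\cG(\ii[H,A]).
\end{equation}
If $\omega$ is symmetric, averaging over $\rho_\phi$ makes $H$ symmetric. Replacing $H_x$ by $\cF(H_x)-\omega(H_x)$ does not change the derivation and gives $H_x\Omega=0$. We always assume both normalizations.

A chain is \emph{silent} if $\Omega$ is an eigenvector of each of its terms. The LGA of a silent chain preserves $\omega$. The map $\cF$ makes every chain silent, and $\cG$ maps silent chains to silent chains. Exchanging two sums in \eqref{eq:filter} gives, for any chain $X$,
\begin{equation}\label{eq:split}
X\equiv\sum_x\cF(X_x)+\sum_y\cG(\ii[H_y,X]).
\end{equation}
These devices are taken from \cite[Appendix D]{Kitaev} and \cite{KS,KSNoether}.

\paragraph{Locality estimates.} We use the following standard consequences of the Lieb--Robinson bound \cite{NSY,NSYfermion}. The exponent $a$ is fixed once, small enough for the finitely many chains that are given. Constants $C$ may depend on $a$ and on the sizes of these chains. \emph{They never depend on $\dim\mathfrak h$.}
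\begin{itemize}
\item[(L1)] If $F$ has size $(\delta,R)$ and $A$ has size $(\epsilon,R)$, then $[F,A]$ has size $(CR^2\delta\epsilon,CR)$.
\item[(L2)] Each of the following maps takes size $(\epsilon,R)$ to size $(C\epsilon,CR)$:
the filters $\cF$ and $\cG$;
$U_F(t)^{\pm1}$ for $F$ of a fixed size;
$U_F(t)^{\pm1}$ for $F$ of size $(\delta,R)$ with $\delta R^2\le1$;
and circuits of bounded depth with gates of diameter at most $R$.
\end{itemize}
For the third item of (L2), group the sites into squares of side $R$.

\subsection{Small automorphisms between symmetric states}

\begin{thm}[Rigidity]\label{thm:rigid}
Let $\omega$ be a symmetric gapped state. There is a constant $C_*$, depending only on $a$ and on the size of the parent Hamiltonian, with the following property. If $F$ has size $(\delta,R)$ with $\delta\le(C_*R)^{-C_*}$ and $U_F\omega$ is symmetric, then $U_F\omega=U_S\omega$ for a symmetric chain $S$.
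\end{thm}

Note that $C_*$ does not depend on the charges. The proof is a Newton iteration with averaging over the group, in the spirit of the rigidity of compact group actions \cite{GK}.

\begin{proof}
We may assume $\delta=(C_*R)^{-C_*}$. In this proof $O(\delta^j)$ denotes an observable or a chain of size $(CR^C\delta^j,CR)$, and $\langle G\rangle=\int_0^1G(t)\dd t$. By (L1), (L2) and Duhamel's formula, if $G=O(\delta)$ and $A=O(\delta^j)$, then $U_G(t)^{\pm1}(A)-A=O(\delta^{j+1})$.

\emph{Step 1.} Let $G=O(\delta)$ and $G_s=(1-s)\langle G\rangle+sG$. Then
\[
\ii\,U_{G_s}^{-1}\partial_sU_{G_s}=\int_0^1U_{G_s}(t)^{-1}\big(G(t)-\langle G\rangle\big)\dd t=O(\delta^2),
\]
because the integral vanishes when the automorphisms are omitted. Hence $U_G=U_{\langle G\rangle}U_{O(\delta^2)}$. Together with \eqref{eq:int}, this has the following consequence. Consider two products of boundedly many LGAs with generators $O(\delta)$. If the sums of the time averages of the generators agree up to $\equiv$ and $O(\delta^2)$, then the products agree up to a factor $U_{O(\delta^2)}$. By (L2) that factor can be put in any position.

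\emph{Step 2.} Suppose that $G=O(\delta)$ and $U_G\omega=\omega$. Then $U_G(H_y)$ annihilates $\Omega$, as does $H_y$. Moreover
\[
U_G(H_y)-H_y=\ii[H_y,\langle G\rangle]+O(\delta^2).
\]
Inserting this in \eqref{eq:split} gives
\begin{equation}\label{eq:core}
\langle G\rangle\equiv P+O(\delta^2),\qquad
P=\sum_x\cF(\langle G_x\rangle)+\sum_y\cG\big(U_G(H_y)-H_y\big).
\end{equation}
The chain $P$ is silent and $O(\delta)$.

\emph{Step 3.} Since $\omega$ and $U_F\omega$ are symmetric, $U_{\rho_\phi(F)}\omega=U_F\omega$. Thus $U_F^{-1}U_{\rho_\phi(F)}$ preserves $\omega$, and its generator has time average $\rho_\phi\langle F\rangle-\langle F\rangle$. Apply \eqref{eq:core} and average over $\phi$. If $S_0$ is the average of $\rho_\phi\langle F\rangle$, we obtain
\[
\langle F\rangle\equiv S_0-P+O(\delta^2)
\]
with $S_0$ symmetric, $P$ silent and both $O(\delta)$. By Step 1, $U_F=U_{S_0}U_{F_1}U_P^{-1}$ with $F_1=O(\delta^2)$. Therefore $U_F\omega=U_{S_0}U_{F_1}\omega$, and $U_{F_1}\omega$ is again symmetric.

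\emph{Step 4.} Iterating Step 3 gives
\[
U_F\omega=U_{S_0}\cdots U_{S_k}U_{F_{k+1}}\omega .
\]
Here $S_k$ is symmetric, and $S_k,F_k$ have size $(\delta_k,R_k)$, with $\delta_0=\delta$, $R_0=R$, $R_{k+1}=CR_k$ and $\delta_{k+1}=CR_k^C\delta_k^2$. For $C_*$ large, induction gives $\delta_k\le\delta^{(3/2)^k}$.

Let $S$ equal $2^{k+1}S_k$ on the time interval $(2^{-k-1},2^{-k}]$. This is a chain with a smaller exponent $a$. Indeed, consider the bound $2^{k+1}\delta_k\ee^{-(s/R_k)^a}$ for large $s$. If $R_k\le\sqrt s$, the last factor is at most $\ee^{-s^{a/2}}$. Otherwise $k\ge c\log s$, and then $2^{k+1}\delta_k\le\ee^{-s^{c'}}$.
As $k\to\infty$, the product $U_{S_0}\cdots U_{S_k}$ converges strongly to $U_S$, and $U_{F_{k+1}}$ converges strongly to the identity. The claim follows.
\end{proof}

To apply the theorem we need generators that are small in norm, whereas our constructions will only control vectors. The next lemma bridges the two. Its approximate projection resembles those in \cite{Hastings}, but it is adapted to the operator at hand.

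\begin{lem}\label{lem:correct}
Let $\omega$ be gapped. Let $B=B^*$ have size $(C,R)$ at $x$, and let $\|B\Omega\|\le\epsilon$. There is $X=X^*$ of size $(CR\epsilon^{1/4},CR)$ at $x$ with $X\Omega=B\Omega$.
\end{lem}

\begin{proof}
We may assume $0<\epsilon\le1$. The observable $Y=\cF(B^2)$ is positive, and $Y\Omega=\omega(B^2)\Omega$ with $\omega(B^2)\le\epsilon^2$. Set
\[
\Pi=\frac{\epsilon^2+\omega(B^2)}{\epsilon^2+Y},\qquad X=B\Pi+\Pi B-\Pi B\Pi .
\]
Then $\Pi\Omega=\Omega$, so that $X\Omega=B\Omega$. Also $\|\Pi\|\le2$ and $\|\Pi Y\Pi\|\le\epsilon^2$.

For a unit vector $\Phi$, let $g(t)=\langle\Pi\Phi,\tau_t(B^2)\Pi\Phi\rangle$. Then $0\le g\le C$ and $\int\sw g\le\epsilon^2$, and $|g'|\le CR^2$ by (L1). Hence $g\ge g(0)/2$ on an interval of length $cg(0)/R^2$ around $0$, on which $\sw\ge c$. It follows that $g(0)^2\le CR^2\epsilon^2$. This bounds $\|B\Pi\|^2$ by $CR\epsilon$, and so $\|X\|\le C(R\epsilon)^{1/2}$.

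Next, replace $B$ and $Y$ by their conditional expectations onto $\cA_{B_x(s)}$, which keeps $Y$ positive. The resolvent identity and (L2) give
\[
\dist(X,\cA_{B_x(s)})\le C\epsilon^{-2}\ee^{-(s/CR)^a}.
\]
This distance is also at most $\|X\|$. The geometric mean of the two bounds, with weights $1/10$ and $9/10$, proves the lemma.
\end{proof}

\subsection{Circuits}

From now on $r$ is a large integer. We write $X\approx Y$ if the difference is $O(r^{-\infty})$, uniformly in positions and in all other parameters. A \emph{circuit} has bounded depth and gates of diameter $O(r)$.

A chain of size $(O(r^{-\infty}),O(r))$ is called \emph{negligible}, and so is its LGA. By (L2), negligible LGAs are closed under products, inverses, and conjugation by circuits and by LGAs of fixed size. They change an observable of size $(1,O(r))$ by $O(r^{-\infty})$. A chain of fixed size whose terms have norm $O(r^{-\infty})$ is negligible, by taking a geometric mean. Duhamel's formula also gives:
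\begin{itemize}
\item[(L3)] Let $A$ have norm one and support of diameter $O(r)$. If two chains of fixed size agree up to $O(r^{-\infty})$ within distance $r$ of that support, then $U_F^{\pm1}(A)\approx U_{F'}^{\pm1}(A)$.
\end{itemize}

\begin{lem}\label{lem:quiet}
Let $\omega$ be gapped, and let $Z$ be a circuit each of whose gates satisfies $\|z\Omega-\Omega\|\approx0$. Then $Z\omega=N\omega$ for a negligible LGA $N$.
\end{lem}

\begin{proof}
It suffices to treat one layer. Write its gates as $z=\ee^{-\ii B}$ with $\|B\|\le\pi$. By the spectral theorem, $\|B\Omega\|\le\frac\pi2\|z\Omega-\Omega\|$. Regard these logarithms as a chain $B$. Lemma~\ref{lem:correct} provides a negligible chain $X$ such that $B-X$ is silent. By \eqref{eq:int}, $U_{B-X}=ZN'$, and $N'$ is negligible because every $U_B(t)$ is a circuit. Since $ZN'\omega=\omega$, we have $Z\omega=ZN'^{-1}Z^{-1}\omega$.
\end{proof}

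The last lemma of this section is a version of the decomposition in \cite{HHKL}.

\begin{lem}\label{lem:circuit}
For $F$ of fixed size there is a circuit $\cC(F)$ of depth four, with gates of diameter at most $2r$, such that $\cC(F)=U_FN$ with $N$ negligible. Each gate is a Lipschitz function of the terms $F_x$ with $x$ in its support.
\end{lem}

\begin{proof}
Truncate each $F_x$ to $B_x(r/10)$, which is a negligible change. Color the squares of a grid of mesh $r$ periodically with four colors. Let $F^j$ and $F^{<j}$ be the sums of the terms anchored in squares of color $j$ and of earlier colors. By \eqref{eq:int}, $U_F$ is the product of the four LGAs generated by $U_{F^{<j}}(t)^{-1}(F^j)$. For each square of color $j$, keep in $F^{<j}$ only the terms anchored within distance $r/3$ of it. By (L3) this is again a negligible change. The contributions of different squares of color $j$ now have disjoint supports, so they generate one layer of gates.
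\end{proof}

\section{Fractional quantum Hall effect}\label{sec:FQHE}

\subsection{Magnetic flux insertion and the main theorem}

Let $\omega$ be a symmetric gapped state. Following \cite{KS}, define
\[
K_{xy}=\cG\big(\ii[H_y,q_x]-\ii[H_x,q_y]\big),\qquad K_{vw}=\sum_{x\in v}\sum_{y\in w}K_{xy}
\]
for disjoint sets $v,w$. We view $K_{vw}$ as a chain with terms anchored at $x\in v$. The $K_{xy}$ are symmetric, change sign when $x$ and $y$ are exchanged, and decay rapidly in $|x-y|$. By \eqref{eq:filter}, $\cF(q_x)=q_x-\sum_yK_{xy}$.

Given a partition of $\ZZ^2$ and bounded real numbers $\theta_v$, put $\beta[\theta]=\exp(\ii\sum_v\theta_vQ_v)$. The chain $\sum_v\theta_v\sum_{x\in v}\cF(q_x)$ is silent. Passing to the interaction picture, we find
\begin{equation}\label{eq:twist}
\beta[\theta]^{-1}\omega=V[\theta]\omega,
\end{equation}
where $V[\theta]$ is generated by $\sum_{\{v,w\}}(\theta_v-\theta_w)\,\beta[t\theta]^{-1}(K_{vw})$. For a single pair $e=(v,w)$ and $\alpha\in\RR$, let
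\begin{equation}\label{eq:Ve}
V_e(\alpha)=\ee^{-\ii\alpha Q_v}\ee^{\ii\alpha(Q_v-K_{vw})},
\quad\text{generated by}\quad
\alpha\,\ee^{-\ii t\alpha Q_v}K_{vw}\ee^{\ii t\alpha Q_v}.
\end{equation}
With $\eta_e=V_e(2\pi)$, we have $V_e(\alpha+2\pi)=V_e(\alpha)\eta_e$.

A \emph{ray} $\ell$ is a half-line of the dual lattice, with endpoint $p$, together with a choice of side. Let $v,w$ be disjoint quadrants or half-planes with apex $p$ that meet exactly along $\ell$, with $v$ on the chosen side. We put $\eta_\ell=\eta_{(v,w)}$ and call
\[
\omega^\ell=\eta_\ell\,\omega
\]
the \emph{defect state}. It describes one flux quantum at $p$. Far from $p$, the automorphism $\eta_\ell$ is either trivial or agrees with its analogue for a full line, which preserves $\omega$ by \eqref{eq:twist}. So $\omega^\ell$ and $\omega$ agree near $x$ up to errors that decay rapidly in $|x-p|$.

For LGAs we write $U\doteq U'$ if $U=uU'$ for an even unitary $u$ with $\dist(u,\cA_{B_p(r)})\approx0$. For states we write $\psi\doteq\psi'$ if there are even unitaries $u_r\in\cA_{B_p(r)}$ with $\|u_r\psi-\psi'\|\approx0$. These are equivalence relations, compatible with the action of LGAs of fixed size.

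A chain is \emph{concentrated} on a set if the norms of its terms decay rapidly with the distance to that set. Formula \eqref{eq:int} gives two rules, for chains of fixed size:
\begin{itemize}
\item[(R1)] If $G-G'$ is concentrated at $p$, then $U_G\doteq U_{G'}$.
\item[(R2)] If $G$ and $G'$ are concentrated on different half-lines from $p$, then
$U_{G+G'}\doteq U_GU_{G'}\doteq U_{G'}U_G$.
\end{itemize}
By (R1), the choice of $v,w$ does not affect $\omega^\ell$ up to $\doteq$. By Lemma~\ref{lem:inv} below, neither does the parent Hamiltonian. Up to $\doteq$ and the sign of the flux, $\omega^\ell$ is the state $\omega^D$ of \cite{BST}.

\begin{defn}
An LGA $U$ \emph{matches the flux quanta} of two symmetric gapped states if $U\omega_1=\omega_2$ and $U\omega_1^\ell\doteq\omega_2^\ell$, uniformly over all rays $\ell$. It is not required to be symmetric.
\end{defn}

Let $\sigma(\omega)$ be the Hall conductance in units of $e^2/h$. It is given by the Kubo formula, a quadratic expression in the $K_{xy}$. We use the following properties \cite{KS,KSNoether}. It depends only on the state, is invariant under symmetric LGAs, is additive under stacking and vanishes on product states. It is multiplied by $k^2$ when $q$ is replaced by $kq$. For free fermions of unit charge it is the Chern number.

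\begin{thm}\label{thm:main}
Let $\omega_1,\omega_2$ be symmetric gapped states. Then $\omega_1\sim\omega_2$ if and only if
\begin{enumerate}
\item[(i)] after stacking with symmetric product states, some LGA matches their flux quanta, and
\item[(ii)] $\sigma(\omega_1)=\sigma(\omega_2)$.
\end{enumerate}
\end{thm}

The necessity of (i) is the following lemma.

\begin{lem}\label{lem:inv}
Up to $\doteq$, the defect state does not depend on the parent Hamiltonian. If $U\omega_1=\omega_2$ and $U$ has a symmetric generator, then $U$ matches the flux quanta.
\end{lem}

\begin{proof}
Let $v$ be the half-plane on the chosen side of $\ell$. Let $\Lambda$ be the half-plane that contains $\ell$ and is bounded by the perpendicular line through $p$. For a chain $X$, let $X_\ell$ be the sum of its terms anchored in $\Lambda$. Call a chain $K$ \emph{admissible} for $\omega$ if it is concentrated on $\partial v$ and the derivation $Q_v-K$ preserves $\omega$. An example is $K_{vv^c}$. Put $\eta(K)=\ee^{2\pi\ii(Q_v-K_\ell)}$, so that $\eta(K_{vv^c})\doteq\eta_\ell$.

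Let $K,K'$ be admissible and $X=K-K'$. For every $A$ we have $0=\omega([X,AH_y])=\omega(A[X,H_y])$, so $[H_y,X]\Omega=0$. Apply \eqref{eq:split} to $X_\ell$. Up to a chain concentrated at $p$, it gives
\[
X_\ell\equiv P=\cF(X_\ell)+\sum_{y\in\Lambda}\cG(\ii[H_y,X]),
\]
and $P$ is silent and concentrated on $\ell$. By \eqref{eq:int} and (R1), $\eta(K')\doteq\eta(K)U_G$, where $G(t)$ is the image of $-2\pi P$ under $\ee^{-2\pi\ii t(Q_v-K)}$. This automorphism preserves $\omega$, so $G$ is silent. Hence $\eta(K')\omega\doteq\eta(K)\omega$, which proves the first claim.

Now let $U=U_F$ with $F$ symmetric, and let $K$ be admissible for $\omega_1$. Integrating $[F_x,Q_v]$ along the evolution gives $U(Q_v-K)\equiv Q_v-K'$ with $K'$ concentrated on $\partial v$. Thus $K'$ is admissible for $\omega_2$. Write $U=U'U_{F_\ell}$, where $U'$ is generated by a chain concentrated on $\Lambda^c$. The same integration shows that $U_{F_\ell}(Q_v-K_\ell)\equiv Q_v-K'_\ell$ up to a chain concentrated at $p$. So $U_{F_\ell}\eta(K)U_{F_\ell}^{-1}\doteq\eta(K')$. As in \eqref{eq:Ve}, $\eta(K')$ has a generator concentrated on $\ell$, and $U'$ changes that generator only by terms concentrated at $p$. Therefore $U\eta(K)U^{-1}\doteq\eta(K')$, and the first claim finishes the proof.
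\end{proof}

\subsection{Construction overview and comparison with previous work}

To prove sufficiency, we divide the plane into large cells and attach an angle $\theta_v$ to each cell. These angles serve as local reference frames for the charge. Any gate becomes symmetric once it is conjugated by $\beta[\theta]$ and the angles are treated as quantum rotors. The conjugated evolution no longer maps $\omega_1$ to $\omega_2$, but it fails only on the walls between cells. We repair the walls using \eqref{eq:twist}. Vortices of $\theta$ leave behind a flux quantum of $\omega_1$ and an opposite flux quantum of $\omega_2$, which hypothesis (i) allows us to remove.

What remains is a phase factor that depends on $\theta$. It is trivial up to symmetric gates when an integer $n$ vanishes. In that case we truncate the rotors and remove all errors with the results of Section~\ref{sec:rigid}. Finally we show that (ii) forces $n=0$.

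Group-valued ancillas and their cocycle phases come from \cite{CGLW}, and the decoration of their walls from \cite{CLV}. The cell-by-cell removal of defects follows Kitaev's homotopical picture of symmetric phases; see \cite{GJF,Kubota}. Those constructions concern invertible states. Here the state in the background is an arbitrary gapped state and is never disentangled.

\subsection{Gauged circuits}

Let $L=1000r$. The \emph{cells} are the squares $[0,L)^2+(iL+jL/2,jL)$ with $i,j\in\ZZ$. Their adjacency graph is a triangular lattice, and non-adjacent cells are at distance at least $L/2$. Its triangles correspond to the \emph{junctions}, where three cells meet. Color the cells by $i-j\bmod3$, and order the vertices of each edge and triangle by color. The \emph{star} of a cell consists of the cell and its six neighbors. A \emph{configuration} $\theta$ assigns an element of $\bbS=\RR/2\pi\ZZ$ to each cell.

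\begin{defn}
A \emph{gauged circuit} from $\omega_1$ to $\omega_2$ is a family of circuits $T[\theta]$, of depth at most ten and with gates of diameter at most $3r$, with the following properties.
\begin{itemize}
\item[(T1)] Each gate is a Borel function $u[\theta]$ of the angles of the cells within distance $3r$ of it, and $u[\theta+c]=\rho_c(u[\theta])$ for $c\in\bbS$. For each $r$, only finitely many such functions occur up to translation.
\item[(T2)] $T[0]=UN$, where $U$ is a fixed LGA with $U\omega_1=\omega_2$ and $N$ is negligible.
\item[(T3)] If $\theta$ vanishes outside one star, then $|\omega_1(T[0]^{-1}T[\theta])|\approx1$.
\end{itemize}
\end{defn}

If $\theta$ and $\theta'$ differ at finitely many cells, then
\[
Y(\theta',\theta)=T[\theta']^{-1}T[\theta]
\]
is a local unitary with a well-defined phase, since all distant gates cancel. This is how (T3) is to be read. If they differ only at $v$, then $Y(\theta',\theta)$ is supported within $40r$ of $v$ and depends only on the angles in the star of $v$.

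\begin{prop}\label{prop:exist}
If $U$ matches the flux quanta of $\omega_1$ and $\omega_2$, then there is a gauged circuit from $\omega_1$ to $\omega_2$.
\end{prop}

\begin{proof}
Superscripts $1,2$ refer to the two states. For an ordered edge $e=(v,w)$, let $\alpha_e\in(-2\pi,0]$ represent $\theta_v-\theta_w$. Let $V^i(\alpha)$ be generated by the sum over all edges of the chains in \eqref{eq:Ve}, and set
\[
S=V^2(\alpha)\,U\,V^1(\alpha)^{-1}.
\]
We would like $S$ to map $\beta[\theta]^{-1}\omega_1$ to $\beta[\theta]^{-1}\omega_2$. These two states and $S$ depend only on differences of angles. We first consider two model geometries with infinite cells.

\emph{Two half-planes.} Here $V^i(\alpha)=V^i[\theta']$ for the real angles $\theta'=(\alpha_e,0)$. By \eqref{eq:twist}, $S$ has the desired property exactly. This includes the case of a single cell.

\emph{Three sectors.} Extend the cells at a junction $p$ to a half-plane and two quadrants. Represent their angles in $[0,2\pi)$. Then $\alpha_e=\theta_v-\theta_w-2\pi\nu_e$ with $\nu_e\in\{0,1\}$. Since $K_{xy}$ is symmetric, the generator of $V^i[\theta]$ differs from the sum of the three generators of $V^i_e(\theta_v-\theta_w)$ by a chain concentrated at $p$. So (R1) and (R2) give
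\[
V^i(\alpha)\doteq\prod_eV^i_e(\theta_v-\theta_w)(\eta^i_e)^{-\nu_e}
\doteq V^i[\theta]\prod_e(\eta^i_e)^{-\nu_e}.
\]
Let $\zeta_e=(\eta^2_e)^{-1}U\eta^1_eU^{-1}$. Using (R2) once more,
\[
S\doteq V^2[\theta]\Big(\prod_e\zeta_e^{\nu_e}\Big)U\,V^1[\theta]^{-1}.
\]
The hypothesis says that $\zeta_e\omega_2\doteq\omega_2$. By \eqref{eq:twist}, we conclude that $S\beta[\theta]^{-1}\omega_1\doteq\beta[\theta]^{-1}\omega_2$. Hence there is a gate $u_p$ in $B_p(r)$ with
\begin{equation}\label{eq:junction}
\|u_pS\beta[\theta]^{-1}\omega_1-\beta[\theta]^{-1}\omega_2\|\approx0 .
\end{equation}
We choose $u_p$ as a function of the three numbers $\alpha_e$, with $u_p=1$ when they vanish.

\emph{The circuit.} Return to the finite cells, and drop the terms $K_{xy}$ with $|x-y|>r$, which are negligible. Let $\cC$ be the circuit given by Lemma~\ref{lem:circuit} for the concatenated generator of $S$. Define
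\[
T[\theta]=\beta[\theta]\Big(\prod_pu_p\Big)\cC\,\beta[\theta]^{-1},
\]
with the conjugation carried out gate by gate. The gates before conjugation depend only on nearby $\alpha_e$. This gives the locality and the covariance in (T1). Property (T2) holds because $S=U$ at $\theta=0$.

If $x$ is within $100r$ of a junction, then the cells near $x$ coincide with the three sectors of that junction. Otherwise $B_x(50r)$ meets at most two cells, separated by a straight line. By (L3) and the two model computations,
\begin{equation}\label{eq:local}
\big\|(T[\theta]\omega_1-\omega_2)|_{\cA_{B_x(r)}}\big\|\approx0
\qquad\text{for all $x$ and $\theta$.}
\end{equation}

To obtain finitely many Borel functions, we round. For fixed $r$, the gates of $\cC$ are Lipschitz in the $\alpha_e$, uniformly in position. So are the local restrictions of the two states that $u_p$ has to relate. Partition the range of the $\alpha_e$ on which a gate depends into finitely many small boxes, one of which is the origin alone. On each box use the gate belonging to one configuration in that box, replaced by an element of a fixed finite net of even unitaries. If the boxes and the net are fine enough, the errors are at most $\ee^{-r}$. Then (T1) holds, and (T2) and \eqref{eq:local} are unaffected.

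\emph{Property (T3).} Let $Y=T[0]^{-1}T[\theta]$, and let $H$ be the parent Hamiltonian of $\omega_1$. By (T2) and \eqref{eq:local},
\[
\omega_1(Y^*H_xY)=(T[\theta]\omega_1)\big(T[0](H_x)\big)\approx\omega_2(U(H_x))=0 .
\]
The left side also decays rapidly in the distance from $x$ to the support of $Y$. Summing over $x$ gives $\omega_1(Y^*[H,Y])\approx0$. The gap inequality yields $1-|\omega_1(Y)|^2\approx0$.
\end{proof}

\subsection{The integer attached to a gauged circuit}

Gauged circuits can be stacked, using the same angles for all layers. For $k\in\ZZ$, the family $T[k\theta]$ is a gauged circuit for the charge $kq$, with the same errors as $T$. The family $T[\theta]^{-1}$ is a gauged circuit from $\omega_2$ to $\omega_1$, because (T2) gives
\[
\omega_2(T[0]T[\theta]^{-1})\approx\overline{\omega_1(T[0]^{-1}T[\theta])}.
\]
Let $\TT=\RR/\ZZ$. A function of several angles is \emph{invariant} if it is unchanged by a common shift. It is \emph{almost invariant} if such shifts change it by $O(r^{-\infty})$. The word \emph{simplex} refers to a vertex, edge or triangle of the adjacency graph.

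\begin{lem}\label{lem:class}
For large $r$, one can attach an integer $n(T)$ to each gauged circuit so that the following holds.
\begin{enumerate}
\item[(i)] It is additive under stacking, changes sign under inversion, and is multiplied by $k^2$ under $T[\theta]\mapsto T[k\theta]$.
\item[(ii)] Suppose $n(T)=0$. Then there are integers $m_v$ and, for each simplex $s$, an invariant Borel function $g_s$ of the angles on $s$ with values in $\TT$, such that
\[
Y(\theta',\theta)\Omega_1\approx\ee^{\ii m_v(\theta_v-\theta_v')}\prod_{s\ni v}\ee^{2\pi\ii(g_s(\theta)-g_s(\theta'))}\;\Omega_1
\]
whenever $\theta$ and $\theta'$ differ only at $v$. Only finitely many $m_v$ and $g_s$ occur up to translation.
\end{enumerate}
The errors, and the required size of $r$, are controlled by the error in {\rm(T3)} alone.
\end{lem}

\begin{proof}
\emph{Step 1: a local potential.} For $\theta$ supported in a star, let $2\pi\varphi(\theta)$ be the argument of $\omega_1(Y(0,\theta))$. By (T3), $Y(0,\theta)\Omega_1\approx\ee^{2\pi\ii\varphi(\theta)}\Omega_1$.

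Let $\theta$ and $\theta'$ differ only at $v$, and let $2\pi\lambda(\theta',\theta)$ be the argument of $\omega_1(Y(\theta',\theta))$. It depends only on the star of $v$, so we may set all other angles to zero. Then $Y(\theta',\theta)=Y(0,\theta')^{-1}Y(0,\theta)$. Hence
\[
Y(\theta',\theta)\Omega_1\approx\ee^{2\pi\ii\lambda(\theta',\theta)}\Omega_1,\qquad
\lambda(\theta',\theta)\approx\varphi(\theta)-\varphi(\theta').
\]
The function $\lambda$ is invariant, by (T1) and the symmetry of $\omega_1$.

For a subset $I$ of a star, put $f_I(\theta)=\sum_{J\subset I}(-1)^{|I\setminus J|}\varphi(\theta|_J)$, where $\theta|_J$ vanishes outside $J$. Then $\varphi=\sum_If_I$. If $I$ contains two non-adjacent cells $w,w'$, then $f_I\approx0$, since the change of $\varphi$ caused by $\theta_w$ is, up to $O(r^{-\infty})$, independent of $\theta_{w'}$. The remaining non-empty sets $I$ are simplices. Therefore
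\begin{equation}\label{eq:potential}
\lambda(\theta',\theta)\approx\sum_{s\ni v}\big(f_s(\theta)-f_s(\theta')\big).
\end{equation}
In particular the right side is almost invariant.

The $f_s$ are built from finitely many operator-valued functions and from local restrictions of $\omega_1$, which range over a compact set. So they form a totally bounded family in the uniform norm. After changing them by at most $\ee^{-r}$, we may assume that only finitely many occur.

\emph{Step 2: cochains.} A $j$-cochain is a Borel function $\bbS^{j+1}\to\TT$, and $d$ is the simplicial coboundary. The invariant cochains compute the Borel cohomology $H^j(\bbS,\TT)$. For $j\ge1$ this is naturally isomorphic to $H^{j+1}(B\bbS,\ZZ)$ \cite{Moore,Wigner}. Thus $H^2=0$ and $H^3\cong\ZZ$, and $\theta\mapsto k\theta$ acts on $H^3$ by $k^2$.

If $\mu$ is almost invariant, then the values $\mu(\theta+c)$, $c\in\bbS$, lie on a short arc. Their mean defines an invariant cochain $\bar\mu\approx\mu$. This operation is additive and commutes with $d$. So an almost invariant cocycle has a cohomology class. The class does not change when the cocycle is changed by a uniformly small amount. Indeed, a small invariant cocycle lifts to a real cocycle $\varepsilon$, and $\varepsilon$ is the coboundary of the mean of $\varepsilon(c,\cdot)$ over $c$.

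Extend a function $f$ of $j$ angles multilinearly to formal sums of points $[\theta]$, and set
\[
\nabla f(\theta_0,\dots,\theta_j)=f\big([\theta_1]-[\theta_0],\dots,[\theta_j]-[\theta_{j-1}]\big).
\]
This is $f$ applied to the $j$-th cup power of $d\iota$, where $\iota(\theta)=[\theta]$. So it is a cocycle. It vanishes if $f$ omits a variable. Call a sum of functions that each omit a variable a \emph{lower term}. Expanding the definition shows that
\[
f(\theta_1,\dots,\theta_j)=\nabla f(0,\theta_1,\dots,\theta_j)+\text{lower terms}.
\]
Suppose that $\nabla f$ is almost invariant and has class zero, so that $\nabla f\approx dg$ with $g$ invariant. Since $dg(0,\cdot)=g+{}$lower terms, we obtain
\begin{equation}\label{eq:lower}
f\approx g+\text{lower terms}.
\end{equation}

\emph{Step 3: the integer.} For a triangle $\tau$, the cocycle $\nabla f_\tau$ is a triple difference of $\sum_sf_s$ in the vertices of $\tau$. By \eqref{eq:potential} it is almost invariant. Let $n_\tau\in\ZZ$ be its class.

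Let $\tau$ and $\tau'$ share an edge $e$. Their remaining vertices have the same color, so they occupy the same slot of $f_\tau$ and $f_{\tau'}$. Give these two vertices a common angle, and view $D=f_\tau+f_{\tau'}+f_e$ as a function of three angles. Let $\mu$ be the $2$-cochain obtained by applying $D$ to the cup product with $\iota$ in that slot and $d\iota$ in the other two. It is a double difference of $\sum_sf_s$ in the vertices of $e$, so it is almost invariant. By the Leibniz rule,
\[
d\mu=\pm\nabla D=\pm(\nabla f_\tau+\nabla f_{\tau'}).
\]
Hence $n_{\tau'}=-n_\tau$. Define $n(T)=n_\tau$ for one fixed triangle. The three operations in (i) add, negate and pull back $\varphi$, so (i) follows.

\emph{Step 4: the trivial class.} If $n(T)=0$, then all $n_\tau$ vanish. Apply \eqref{eq:lower} to each $f_\tau$. Remove the invariant part $g_\tau$, discard the error, and assign the lower terms to edges and vertices. The new potential has no triangle terms, and its differences at one cell are still almost invariant.

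Consequently each new $\nabla f_e$ is almost invariant. Since $H^2=0$, we can use \eqref{eq:lower} to remove the edge terms in the same way. Finally each remaining $\nabla f_v$ is close to an invariant $1$-cocycle. Such a cocycle has the form $\chi(\theta_1-\theta_0)$ with $\chi$ a Borel homomorphism, so $\chi(\theta)=m_v\theta/2\pi$ with $m_v\in\ZZ$. Every choice depended on one function from a finite set, so only finitely many data occur. Together with \eqref{eq:potential}, this proves (ii).
\end{proof}

\subsection{Finite-dimensional ancillas}

\begin{prop}\label{prop:trunc}
Let $T$ be a gauged circuit from $\omega_1$ to $\omega_2$. If $n(T)=0$ for one sufficiently large $r$, then $\omega_1\sim\omega_2$. The required size of $r$ depends only on the sizes of the parent Hamiltonians and of the generator of $U$, and on the error bounds in {\rm(T2)} and {\rm(T3)}. In particular it does not depend on the charges.
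\end{prop}

\begin{proof}
Add the scalar gates $\ee^{-2\pi\ii g_s(\theta)}$ to $T$. They are covariant because $g_s$ is invariant. By Lemma~\ref{lem:class}(ii), we now have
\begin{equation}\label{eq:clean}
Y(\theta',\theta)\Omega_1\approx\ee^{\ii m_v(\theta_v-\theta'_v)}\Omega_1
\end{equation}
whenever $\theta$ and $\theta'$ differ only at $v$.

Attach to each site a bosonic rotor $L^2(\bbS)$ on which the symmetry acts by shifts. One rotor in each cell carries the angle $\theta_v$, and the others are idle. Each gate $u[\theta]$ defines a multiplication operator $\hat u$, which is symmetric by (T1). A cell meets boundedly many gates. So the $\hat u$ can be arranged in a circuit whose gates within each layer have disjoint supports, rotors included.

\emph{Two truncations.} Let $E_M$ project each rotor onto the span of the functions $\ee^{\ii m\theta}$ with $|m|\le M$. Write $\hat u=\ee^{\ii b}$ with $b$ bounded, even and symmetric. The unitary
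\[
u^{\rm sym}=\exp(\ii E_MbE_M)
\]
on the truncated space is symmetric. It converges strongly to $\hat u$ as $M\to\infty$, and so does its adjoint.

For the second truncation, choose offsets $o_v\in\bbS$. By evaluation, identify the truncated rotor of $v$ with the functions on the $2M+1$ points $o_v+2\pi\ZZ/(2M+1)$. Let $u^{\rm cl}$ be multiplication by $u[\theta]$ on this grid. It is unitary, and pointwise identities between the $u[\theta]$ remain exact for the $u^{\rm cl}$.

The matrix elements of $u^{\rm cl}$ are Riemann sums for those of $\hat u$. As functions of the offsets, Riemann sums of a bounded Borel function converge in $L^2$ to its integral, as one sees from its Fourier series. Take $o_v$ periodic in $v$, with a period so large that the offsets entering any one gate are independent variables. There are finitely many gates up to periods, and each has countably many matrix elements. Hence all matrix elements converge along a subsequence of $M$, for some choice of the offsets. Since the limit is unitary, $u^{\rm cl}$ converges strongly to $\hat u$, and so does its adjoint.

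Let $T^{\rm sym}$ and $T^{\rm cl}$ be the two resulting circuits. Let $\xi$ be the state in which every rotor is in the constant function, and let $\Psi$ be the GNS vector of $\omega_1\otimes\xi$. A parent Hamiltonian for this state is obtained by adding on-site projections to that of $\omega_1$. Its size does not depend on $M$.

\emph{Comparison of the circuits.} Write $u^{\rm sym}=u^{\rm cl}\cdot(u^{\rm cl})^{-1}u^{\rm sym}$ for each gate, and move the second factors to the right. This gives $T^{\rm sym}=T^{\rm cl}Z_2$. Each gate $z$ of the circuit $Z_2$ is a factor $(u^{\rm cl})^{-1}u^{\rm sym}$ conjugated by boundedly many gates of $T^{\rm cl}$. Thus $z$ converges strongly to $1$. There are finitely many such $z$ up to translation. On the support of $z$, the vector $\Psi$ occupies a finite-dimensional subspace that is independent of $M$. So we can fix $M\ge\max|m_v|$ such that $\|z\Psi-\Psi\|\le\ee^{-r}$ for all of them.

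Next, pass from the configuration $0$ to $\theta$ by switching on the angles one color at a time. Cells of the same color are not adjacent. Their unitaries $Y$ therefore have disjoint supports and do not depend on each other's angles. This gives
\[
T[\theta]=T[0]\prod_{j=0}^2\ \prod_{v\text{ of color }j}Y_v(\theta),
\]
where $Y_v(\theta)$ switches $\theta_v$ on in the presence of the earlier colors. The identity is exact for every finite part of the circuit. Consequently
\[
T^{\rm cl}=T[0]\,\chi\,Z_1 .
\]
Here $\chi$ is the on-site multiplication by $\prod_v\ee^{\ii m_v\theta_v}$ on the grids, and $Z_1$ is the circuit with gates $\ee^{-\ii m_v\theta_v}Y_v(\theta)$. By \eqref{eq:clean}, these gates also satisfy $\|z\Psi-\Psi\|\approx0$.

\emph{Conclusion.} Apply Lemma~\ref{lem:quiet} to $Z_1Z_2$, and then use (T2). We obtain
\[
T^{\rm sym}(\omega_1\otimes\xi)=N(\omega_2\otimes\chi\xi)
\]
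with $N$ negligible, uniformly in $M$. The state $\chi\xi$ is a symmetric product state. The left side is symmetric, and $T^{\rm sym}$ has a symmetric generator. For large $r$, the generator of $N$ meets the threshold of Theorem~\ref{thm:rigid} for $\omega_2\otimes\chi\xi$. So $N$ can be replaced by an LGA with a symmetric generator.
\end{proof}

\subsection{Proof of the main theorem}

It remains to relate $n(T)$ to the Hall conductance. We do this by comparison with one example, for which we need a uniform version of \cite[Proposition 3.8]{BBR}. A state is \emph{short-range entangled} if an LGA maps it to a product state.

\begin{lem}\label{lem:SRE}
Let $\omega$ be symmetric and short-range entangled. For each ray there are homogeneous unitaries $u_r\in\cA_{B_p(r)}$ with $\|u_r\omega-\omega^\ell\|\approx0$, uniformly in $\ell$.
\end{lem}

\begin{proof}
Let $U\omega=\xi$ be a product state, and let $\pi_x$ project on the orthogonal complement of its vector at $x$. The numbers $(U\omega^\ell)(\pi_x)$ decay rapidly in $|x-p|$. So applying $\prod_{x\notin B_p(r/2)}(1-\pi_x)$ changes the GNS vector of $U\omega^\ell$ by $O(r^{-\infty})$. After normalization, the result is an even pure state that equals $\xi$ outside $B_p(r/2)$. Such a state is $u\xi$ for a homogeneous unitary $u$ in that ball. Approximate $U^{-1}(u)$ by a homogeneous unitary in $B_p(r)$.
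\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity follows from Lemma~\ref{lem:inv} and the invariance of $\sigma$. For sufficiency, absorb the product states of (i) into $\omega_1$ and $\omega_2$. Proposition~\ref{prop:exist} gives a gauged circuit $T$.

\emph{The example.} Let $h$ be a finite-range, translation invariant one-particle Hamiltonian with a gap at zero and Chern number one. For $0\le t\le\pi/2$, the operators
\[
h_t=\begin{pmatrix}h\cos t&\sin t\\ \sin t&-h\cos t\end{pmatrix}
\]
satisfy $h_t^2=h^2\cos^2t+\sin^2t$. So they are uniformly gapped, and $h_{\pi/2}$ is on-site. Let $\omega_*$ be the Fermi sea of $h_0$. Give the fermions of the first layer charge $2$, and those of the second layer charge $0$. Then $\sigma(\omega_*)=4$. The spectral flow \cite{BMNS,NSYfermion}, followed by an on-site rotation, maps $\omega_*$ to a symmetric product state $\xi_*$.

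This LGA matches the flux quanta. Indeed, a symmetric product state is its own defect state. For $\omega_*$, let $\eta$ and $u_r$ be the flux insertion and the unitaries of Lemma~\ref{lem:SRE} for the charges $(1,0)$. The flux insertion for the charges $(2,0)$ is $\eta^2$. The state $\eta^2\omega_*$ is within $O(r^{-\infty})$ of $\eta(u_r)u_r\,\omega_*$, and the unitary $\eta(u_r)u_r$ is even. So there is a gauged circuit $T_*$ from $\omega_*$ to $\xi_*$.

\emph{The comparison.} Fix a large $r$, and let $n=n(T)$ and $n_*=n(T_*)$. We have no bound on these integers, so we cannot afford to stack that many copies. Instead we rescale the charges, which does not increase any error. By Lagrange's four-square theorem,
\[
|n_*|=\sum_{i=1}^4k_i^2,\qquad |n|=\sum_{j=1}^4l_j^2
\]
for some integers $k_i,l_j$. Stack the four gauged circuits $T[k_i\theta]$, for the charges multiplied by $k_i$, with the four gauged circuits $T_*[l_j\theta]^{\pm1}$, for the charges multiplied by $l_j$. By Lemma~\ref{lem:class}(i), the integer of the stack is $|n_*|n\pm|n|n_*$. We choose the sign so that it vanishes.

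The stack has eight layers, and the sizes and error bounds of each layer do not depend on $k_i,l_j$. So Proposition~\ref{prop:trunc} applies, provided $r$ was chosen large enough at the outset. The initial and final states of the stack are then in the same phase and have the same Hall conductance. This means that
\[
|n_*|\big(\sigma(\omega_1)-\sigma(\omega_2)\big)\pm4|n|=0 .
\]
By (ii), $n=0$. Proposition~\ref{prop:trunc}, applied to $T$ itself, gives $\omega_1\sim\omega_2$.
\end{proof}

\section{Periodic states and invertibility}\label{sec:special}

Condition (i) of Theorem~\ref{thm:main} asks for intertwiners that are uniformly almost local. For periodic data this is automatic. It is enough that the defect states be locally comparable in the sense of \cite{BST}, through even unitaries. By Kadison's transitivity theorem, this says that they lie in the same superselection sector and have the same parity.

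\begin{prop}
Let $U\omega_1=\omega_2$. Suppose that the two states, their parent Hamiltonians and the generator of $U$ are invariant under a common lattice of translations of rank two. If for every ray the states $U\omega_1^\ell$ and $\omega_2^\ell$ are related by an even unitary in $\cA$, then $U$ matches the flux quanta.
\end{prop}

\begin{proof}
There are finitely many rays up to translation, so we may fix one. Let $\omega=\omega_2$ and $\psi=(\eta^2_\ell)^{-1}U\eta^1_\ell\omega_1$. We must show that $\psi\doteq\omega$. By assumption, $\psi$ is given by an even vector $\Phi$ in the GNS space of $\omega$. It is gapped, with a parent Hamiltonian $H'$ transported from that of $\omega_1$, and $H'_x\Phi=0$.

Near $x$, the states $\psi$ and $\omega$ agree up to errors that decay rapidly in $|x-p|$. Hence $\|H'_x\Omega\|$ decays rapidly as well. By Lemma~\ref{lem:correct}, $H'=P+X$, where the terms of the chain $P$ annihilate $\Omega$, and $X\in\cA$ satisfies $\dist(X,\cA_{B_p(r)})\approx0$.

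Denote also by $P$ the GNS generator with $P\Omega=0$. Then $\Phi$ is the unique ground state of $P+X$, with some energy $E$ and gap at least one. Choose an even local $A$ with $\langle\Phi,A\Omega\rangle=1$. Then $\Phi=Y\Omega$, where
\[
Y=\int\sw(t)\,\ee^{-\ii tE}\,\big(\ee^{\ii t(P+X)}\ee^{-\ii tP}\big)\big(\ee^{\ii tP}A\ee^{-\ii tP}\big)\dd t .
\]
Both brackets belong to $\cA$. For $|t|\le r^{a/2}$, the Lieb--Robinson bound puts them within $O(r^{-\infty})$ of $\cA_{B_p(r/2)}$. The decay of $\sw$ controls the remaining times, so the same holds for $Y$.

Let $B$ be even, of norm one, and supported outside $B_p(r)$. Clustering in gapped states \cite{HK}, whose constant can be taken to involve only the smaller support, gives
\[
\psi(B)=\omega(Y^*BY)\approx\omega(Y^*YB)\approx\omega(B).
\]
Both states vanish on odd operators. So the restrictions of $\Phi$ and $\Omega$ to the commutant of the matrix algebra $\cA_{B_p(r)}$ are $O(r^{-\infty})$ apart in norm. By Uhlmann's theorem there is a unitary $u_r\in\cA_{B_p(r)}$ with $|\langle\Omega,u_r\Phi\rangle|\approx1$. It is obtained from the polar decomposition of the density of the even functional $\langle\Omega,\cdot\,\Phi\rangle$ on $\cA_{B_p(r)}$, so it can be chosen even.
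\end{proof}

We return to the question of \cite{BST}. A symmetric state $\omega$ is \emph{symmetric invertible} if $\omega\otimes\omega'$ is short-range entangled for some symmetric $\omega'$. Such a state is gapped: apply $\mathrm{id}\otimes\omega'$ to a parent Hamiltonian of the stack. Its index $\mathcal I(\omega)$ from \cite{BST} is the charge of the flux quantum. It equals $\sigma(\omega)$ up to a fixed sign convention \cite{KS,BST}.

\begin{cor}\label{cor:inv}
Consider either spin systems, or CAR algebras with the particle number as charge. Two symmetric invertible states satisfy $\omega_1\sim\omega_2$ if and only if $\mathcal I(\omega_1)=\mathcal I(\omega_2)$ and the states are related by an LGA after stacking with product states.
\end{cor}

\begin{proof}
Only sufficiency needs proof. First let $\psi_1,\psi_2$ be symmetric and short-range entangled, with equal Hall conductance. After stacking with symmetric product states, some LGA $U$ maps $\psi_1$ to $\psi_2$. By Lemma~\ref{lem:SRE}, each defect state is created by homogeneous unitaries near $p$. For spins they are even. For electrons they change the charge by $\pm\sigma$, so their parity is $(-1)^\sigma$ for both states. Hence $U$ matches the flux quanta, and $\psi_1\sim\psi_2$ by Theorem~\ref{thm:main}.

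Now let $\omega'$ be a symmetric inverse of $\omega_2$, and put $\psi_i=\omega_i\otimes\omega'$. By hypothesis both states are short-range entangled after stacking with product states, which an on-site rotation makes symmetric. So $\psi_1\sim\psi_2$. The complex conjugate $\bar\psi_2$ has the opposite Hall conductance. By the first paragraph, $\psi_2\otimes\bar\psi_2$ is then in the phase of a product state. Therefore
\[
\omega_1\sim\omega_1\otimes\psi_2\otimes\bar\psi_2
=\omega_2\otimes\psi_1\otimes\bar\psi_2
\sim\omega_2\otimes\psi_2\otimes\bar\psi_2\sim\omega_2 ,
\]
where the equality is a reordering of layers.
\end{proof}

\begin{rem}
Neither condition of Theorem~\ref{thm:main} implies the other. The pair $\omega_*,\xi_*$ satisfies (i) but not (ii); it is a fermionic analogue of the bosonic integer Hall states \cite{SL}. Conversely, give the two layers of $\omega_*$ the charges $3$ and $1$. This state is short-range entangled and has $\sigma=8$. Eight copies of the Fermi sea of $h$ also have $\sigma=8$. Their Majorana Chern number is $16$, and Sopenko \cite{Sopenko} proved that a free state is not stably short-range entangled unless this number is divisible by $48$. So the Hall conductance alone does not determine the phase, even for invertible states.
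\end{rem}

\end{document}
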